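# The Beilinson–Bloch–Kato conjecture in analytic rank zero for Rankin–Selberg motives of arbitrary ranks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi_0$ and $\Pi_1$ be regular algebraic, conjugate self-dual cuspidal representations of $\mathrm{GL}_{n_0}$ and $\mathrm{GL}_{n_1}$ over a CM field of degree greater than $2$, with $n_0$ even and $n_1$ odd. We prove that if $L(\frac12,\Pi_0\times\Pi_1)\neq0$, then the associated Bloch–Kato Selmer group vanishes, under a sign condition and a condition on the $\ell$-adic image. The two ranks are unrelated, the weights need not interlace, and nothing is assumed modulo $\ell$. In particular, the theorem applies, at every prime $\ell$, to the product of any odd and any even symmetric power of two geometrically non-isogenous modular elliptic curves without complex multiplication. The main step enlarges $(\Pi_0,\Pi_1)$ to an endoscopic Gan–Gross–Prasad pair on definite unitary groups whose central value is still nonzero.

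**Contents.** 1. Introduction. 2. Galois cohomology and Selmer groups. 3. Preliminaries on automorphic representations. 4. Level-raising at a non-tempered point. 5. Completion to an interlacing pair. 6. Cohomology of unitary Shimura varieties. 7. An explicit reciprocity law. 8. Proof of main theorems.

## 1. Introduction

The Beilinson–Bloch–Kato conjecture predicts that the Selmer group of a motive of weight $-1$ is zero when its central $L$-value is nonzero. Liu, Tian, Xiao, Zhang and Zhu [LTXZZ] proved this for Rankin–Selberg motives of $\mathrm{GL}_n\times\mathrm{GL}_{n+1}$ in minimal weight, where the Gan–Gross–Prasad conjecture supplies both a period and a cycle. In this article we treat $\mathrm{GL}_{n_0}\times\mathrm{GL}_{n_1}$ for all $n_0$, $n_1$ of opposite parity.

### 1.1. Main results

Let $F$ be a CM field with maximal totally real subfield $F^+$. We begin with the most concrete case.

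**Theorem 1.1.1.** *Suppose $F^+\neq\mathbb Q$. Let $Y$ and $Y'$ be modular elliptic curves over $F^+$ that have no complex multiplication and are not isogenous over $\overline F$. Let $a\geq1$ be odd and $b\geq0$ even, and put $n=\frac{a+b+1}2$. If $L(n,\mathrm{Sym}^aY_F\times\mathrm{Sym}^bY'_F)\neq0$, then*
$$H^1_f\big(F,\mathrm{Sym}^aH^1(Y_{\overline F},\mathbb Q_\ell)\otimes\mathrm{Sym}^bH^1(Y'_{\overline F},\mathbb Q_\ell)(n)\big)=0$$
*for every prime $\ell$.*

**Remark 1.1.2.** For unbounded $a$, this was known when $|a-b|=1$ [LTXZZ, Theorem 1.1.1] and when $b=0$ (Peng [Pe]), in both cases for all but finitely many $\ell$.

The general theorem needs three definitions. Fix a CM type of $F$.

**Definition 1.1.3.** An automorphic representation $\Pi$ of $\mathrm{GL}_N(\mathbb A_F)$ is *regular* if

1. it is an isobaric sum of conjugate self-dual cuspidal representations;
2. at each archimedean place it is induced from $N$ distinct characters $(z/\bar z)^a$;
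3. the exponents $a$, called the *weights*, all lie in $\mathbb Z$ or all lie in $\frac12+\mathbb Z$.

We call $\Pi$ *integral* or *half-integral* accordingly. Given $\iota\colon\mathbb C\simeq\overline{\mathbb Q}_\ell$, we let $\rho_\Pi$ be the Galois representation attached to $\Pi$ in the first case and to $\Pi|\det|^{1/2}$ in the second. It has weight $0$ or $-1$, respectively.

Let $\Pi_0$ be cuspidal and half-integral of even rank $n_0$, and let $\Pi_1$ be cuspidal and integral of odd rank $n_1$. These are exactly the regular algebraic, conjugate self-dual cuspidal representations of these ranks. Put $\rho_\alpha=\rho_{\Pi_\alpha}$ and $V=\rho_0\otimes\rho_1$.

**Definition 1.1.4.** Let $a_1>\dots>a_{n_0}$ be the weights of $\Pi_0$ at an archimedean place. An interval $(a_{i+1},a_i)$ is an *empty odd gap* if $i$ is odd and the interval contains no weight of $\Pi_1^\vee$ at that place. The pair $(\Pi_0,\Pi_1)$ is *unobstructed* if at least one of the following holds:

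- (a) the total number of empty odd gaps is even;
- (b) some empty odd gap has length at least $4$;
- (c) $\Pi_0$ is square-integrable at a finite place that is not split over $F^+$.

**Definition 1.1.5.** We say that $\iota$ is *admissible* if the following hold.

- **(L1)** Both $\rho_0$ and $\rho_1$ are irreducible on $\Gamma_{F(\mu_{\ell^\infty})}$.
- **(L2)** Every irreducible constituent of $\mathrm{Ind}_F^{F^+}V$ has a nonzero vector fixed by some $\gamma\in\Gamma_{F^+_{\mathrm{rflx}}}\smallsetminus\Gamma_F$ such that, with $\xi=\epsilon(\gamma)$:
  - $\xi\neq\pm1$;
  - $1$ is a simple eigenvalue of $\gamma^2$ on each of $\rho_0$, $\rho_1$ and $V$;
  - $-\xi$ is not an eigenvalue of $\gamma^2$ on $\rho_0$ or $\rho_1$.

Here $\epsilon$ is the cyclotomic character and $F_{\mathrm{rflx}}$ is the reflexive closure of [LTXZZ, Definition 3.3.2].

**Theorem 1.1.6.** *Suppose that $F^+\neq\mathbb Q$ and that $(\Pi_0,\Pi_1)$ is unobstructed. If $L(\frac12,\Pi_0\times\Pi_1)\neq0$, then $H^1_f(F,V)=0$ for every admissible $\iota$.*

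**Remark 1.1.7.** We comment on the hypotheses.

1. Condition (a) holds whenever both sets of weights are symmetric about $0$. Indeed, $i\mapsto n_0-i$ pairs off the empty odd gaps, and the middle gap contains the weight $0$. This covers all pairs of minimal weight.
2. Admissibility concerns only the image in characteristic zero. The prime $\ell$ may be $2$, and it may divide the discriminant and the conductors.
3. The theorem assumes neither the nonvanishing of auxiliary $L$-values nor [LTXZZ, Hypothesis 3.2.10].

The passage to arbitrary ranks rests on the following nonvanishing theorem, which holds over every CM field.

**Theorem 1.1.8.** *Suppose that $(\Pi_0,\Pi_1)$ is unobstructed and that $L(\frac12,\Pi_0\times\Pi_1)\neq0$. Put $N=n_0+2n_1$. Then there are regular representations $A=\Pi_0\boxplus\cdots$ and $B=\Pi_1^\vee\boxplus\cdots$ of ranks $N$ and $N+1$ such that*

- *their weights interlace, that is, $b_1>a_1>b_2>\dots>a_N>b_{N+1}$ at every archimedean place;*
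- $L(\frac12,A\times B^\vee)\neq0$.

**Remark 1.1.9.** We prove nothing in analytic rank one, for obstructed pairs, or about Selmer groups when $F^+=\mathbb Q$. As in [LTXZZ], we use the endoscopic classification for unitary groups [Mok, KMSW].

### 1.2. Road map for the article

The proof has two halves. The first, in §§3–5, establishes Theorem 1.1.8.

The Burger–Sarnak method gives cusp forms with prescribed weights and nonzero central value against a given representation. Peng [Pe] used it to reduce the case $n_1=1$ to an endoscopic form of [LTXZZ]. For general $n_1$, the forms it gives have too many weights. We place the surplus weights far apart and separate them by the weights of a representation induced from a Hecke character $\chi$. This requires $L(\frac12,\chi\times\Xi^\vee)\neq0$ for two given cusp forms $\Xi$.

We deduce this nonvanishing from the vanishing of Selmer groups, which can be arranged by twisting $\chi$. The deduction, in §4, starts from a nonzero period of a non-tempered form with parameter $\Xi\boxplus\chi[2]$, and raises the level at primes $q\equiv-1\pmod{\ell^m}$. Congruences at non-tempered points have been used to construct Selmer classes by Bellaïche, Bellaïche–Chenevier [BC1] and Skinner–Urban [SU]; see also Wan [Wa]. What we add is that the period survives the congruence.

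The second half, in §§6–8, runs the level-raising argument of Bertolini–Darmon [BD] and [LTXZZ] for the pair $(A,B)$. All the geometry at the auxiliary prime is taken from [LTXZZ, §5]. Their arithmetic level-raising theorem is not available, because $\rho_A$ is reducible. We replace it by the vanishing of adjoint Selmer groups, due to Newton–Thorne and Thorne [Th], and an identity for adjugate matrices. The facts that we need about the cohomology of Shimura varieties are proved in §6.

The Galois-theoretic lemmas used in both halves are collected in §2.

### 1.3. Notations and conventions

- $\Gamma_F$ is the absolute Galois group, $c$ is complex conjugation, and $W^c$ is the conjugate of a representation $W$.
- $S$ is a sufficiently large finite set of places, stable under $c$ and containing those above $\ell$.
- $E/\mathbb Q_\ell$ is a sufficiently large finite extension, with ring of integers $O$ and uniformizer $\lambda$.
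- *Pure* means geometric, with pure Weil–Deligne representation at every finite place. The Hodge–Tate number of $\epsilon$ is $-1$.
- If $W$ is pure of weight at least $-1$, then the local group $H^1_f$ equals $H^1$ away from $\ell$ and $H^1_g$ above $\ell$. We use this without comment.
- Several arguments involve a sequence of auxiliary primes. *Bounded* means bounded along the sequence, and $C$ denotes a constant that may change from line to line. A sequence in $O$ is *almost invertible* if its valuations are bounded.

## 2. Galois cohomology and Selmer groups

In §2.1 we find elements of $\Gamma_F$ in general position. In §2.2 we prove a rigidity statement for Cayley–Hamilton modules. In §2.3 we make Selmer groups vanish by twisting.

### 2.1. Elements in general position

Let $\rho$ be a semisimple representation of $\Gamma_F$ that is a sum of pure representations, one of which is $\epsilon$. Let $\mathbf G$ be the Zariski closure of its image and $\mathbf T$ a maximal torus. Let $\mathbf T_1$ be the identity component of $\ker\epsilon|_{\mathbf T}$. Put $F_\infty=F(\mu_{\ell^\infty},(O_{F,S}^\times)^{1/\ell^\infty})$.

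**Lemma 2.1.1.**

1. *A character of $\mathbf T$ that is trivial on $\mathbf T_1$ and occurs in a representation of weight $k$ has Hodge–Tate number $k/2$.*
2. *The Zariski closure of $\rho(\Gamma_{F_\infty})$ contains $\mathbf T_1$.*
3. *Let $W_i$ be pairwise non-isomorphic, absolutely irreducible constituents of $\rho$ with $W_i^{\mathbf T_1}=0$. Let $H_i\subseteq H^1(F,W_i)$ be finite-dimensional subspaces. Then the image of $\Gamma_{F_\infty}\cap\ker\rho$ spans $\bigoplus_i\mathrm{Hom}(H_i,W_i)$.*

*Proof.* In (1), the character is a rational power of $\epsilon$, and purity determines the exponent.

For (2), the quotient of $\mathbf G$ by this closure is reductive and solvable, so its identity component is a torus. The Kummer subgroup, a sum of copies of $\mathbb Z_\ell(1)$, therefore has finite image in the quotient. Hence the characters of the torus are geometric characters of a cyclotomic Galois group, and so are rational powers of $\epsilon$.

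For (3), the Lie algebra of $\rho(\Gamma_F)$ is reductive and has no invariants in $W_i$, so $H^1(\rho(\Gamma_F),W_i)=0$. Moreover $W_i\not\simeq\epsilon$. Thus restriction to $\Gamma_{F_\infty}\cap\ker\rho$ is injective on $H_i$. The span in question is a $\Gamma_F$-submodule, so Schur's lemma finishes the proof. ∎

### 2.2. Rigidity

Fix a finite extension $F'/F$ and an integer $h$. A finite $O[\Gamma_F]$-module is *good* if, at each $\ell$-adic place of $F'$, it is a subquotient of a lattice in a semistable representation with Hodge–Tate numbers in $[-h,h]$. A finitely generated module is good if its finite quotients are. We enlarge $F'$ and $h$ when convenient, but never along a sequence of primes.

By a theorem of T. Liu [Liu], a good lattice is semistable over $F'$.

**Lemma 2.2.1.** *Let $T$ be a lattice and $m$ a positive integer. Let $M$ be sufficiently large and $w\mid\ell$. If a class in $H^1(F_w,T/\lambda^M)$ defines a good extension, then its reduction modulo $\lambda^m$ comes from $H^1_g(F_w,T)$.*

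*Proof.* The classes that define good extensions form an inverse system of finite sets. Its limit lies in $H^1_g(F_w,T)$ by Liu's theorem. ∎

Let $\Pi=\boxplus_i\Pi^{(i)}$ be regular, with cuspidal summands, and write $\rho=\rho_\Pi=\bigoplus_i\rho^{(i)}$. Let $R$ be the universal deformation ring of the residual determinant of $\rho$ on $\Gamma_{F,S}$, for determinants with the same conjugate self-duality as $\rho$. Let $\mathcal E$ be the associated Cayley–Hamilton algebra. Then $R$ is Noetherian and $\mathcal E$ is finite over $R$ [Ch, WE].

**Lemma 2.2.2.** *Suppose that each $\rho^{(i)}$ is irreducible on $\Gamma_{F(\mu_{\ell^\infty})}$, and that $H^1_f(F,\rho^{(i)}\otimes\rho^{(j)\vee})=0$ for $i\neq j$. Then there is $\eta\in R$ with $\eta(\rho)\neq0$ and the following property. For every good $\mathcal E$-module $H$, the action of $\mathcal E$ on $\eta H$ factors through the image of $\mathcal E$ in $\mathrm{End}(\rho)$.*

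*Proof.* Let $\mathcal E'$ be the quotient of $\mathcal E$ by the common annihilator of all finite good modules. By compactness, every finite quotient of $\mathcal E'$ is good. Let $\mathfrak q\subset R$ be the prime corresponding to $\rho$. The radical of $\mathcal E'_{\mathfrak q}$ is the kernel of $\mathcal E'_{\mathfrak q}\to\mathrm{End}(\rho)$, and it suffices to show that it is zero. By Nakayama's lemma, it is enough that every extension $H$ of one $\rho^{(i)}$ by another splits.

Such an $H$ is potentially semistable by Liu's theorem. If the two constituents differ, it splits by hypothesis.

Suppose that $H$ is a nonsplit extension of $\rho^{(i)}$ by itself. Then $H$ is free over $\mathrm{End}_{\mathcal E}(H)=E[\varepsilon]$, through which $R$ acts. Let $e\in\mathcal E\otimes_RE[\varepsilon]$ be any idempotent lifting the projector onto $\rho^{(i)}$. Its corner is a matrix algebra with the standard trace [BC1, Theorem 1.4.4]. So the trace of $x\in\mathcal E$ on $H$ is $\mathrm{tr}(ex)$. The anti-involution given by conjugate self-duality preserves $\mathrm{tr}$ and permutes such idempotents. Hence $H$ is a conjugate self-dual deformation of $\rho^{(i)}$.

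This contradicts [Th, Theorem A], which states that $H^1_f(F^+,\mathrm{ad}\,\rho^{(i)})=0$ when $\rho^{(i)}$ is irreducible on $\Gamma_{F(\mu_{\ell^\infty})}$. ∎

### 2.3. Anticyclotomic twists

We call an absolutely irreducible pure representation $W$ of weight $k\in\{-1,0,1\}$ *balanced* if

- $W^c\simeq W^\vee(-k)$ and $W^c\not\simeq W$;
- $k/2$ is not a Hodge–Tate number of $W$;
- $H^1_f(F,W)$ and $H^1_f(F,W^\vee(1))$ have the same dimension, and this dimension is even if $k=-1$.

By the Euler characteristic formula, the two dimensions agree when exactly half of all the Hodge–Tate numbers of $W$ are negative.

**Lemma 2.3.1.** *Let $\mathcal W$ be a finite set of balanced representations, and let $V'$ be semisimple and pure of weight $-1$. For every $m$ there are a degree one place $w\notin S$, split over $F^+$, and a homomorphism $\varphi_w\colon\Gamma_F\to\Delta=\mathbb Z/\ell^m$ with the following properties, as $m$ varies.*

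1. *$\varphi_w$ is totally ramified at $w$, unramified elsewhere, and trivial at $S$.*
2. *$\det(1-\mathrm{Frob}\mid V')$ is almost invertible at $w$ and at $w^c$.*
3. *View characters of $\Delta$ as characters of $\Gamma_F$ through $\varphi=\varphi_w-\varphi_w^c$. Let $\theta\in O[\Delta]$ have almost invertible augmentation. Then, for large $m$, there is a character $\psi$ with $\psi(\theta)\neq0$ and $H^1_f(F,W\otimes\psi)=0$ for all $W\in\mathcal W$.*

The idea is to make a height pairing of Mazur–Tate type nondegenerate by the choice of $w$.

*Proof.* Enlarge $S$ so that $O_{F,S}$ is principal. For $W\in\mathcal W$, choose a lattice $T$. Choose cocycles $s_i$ and $s'_j$, valued in $T$ and $T^\vee(1)$, that give bases of the two Selmer groups. Each $s_i\cup s'_j$ is locally trivial, hence zero in $H^2(\Gamma_{F,S},E(1))$. After scaling, we have $s_i\cup s'_j=d\eta_{ij}$ for integral cochains $\eta_{ij}$. For $g\in\Gamma_{F_\infty}$ with no eigenvalue $1$ on $W$, put
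$$h_{ij}(g)=\eta_{ij}(g)-\big\langle(g-1)^{-1}s_i(g),\,s'_j(g)\big\rangle .$$

*Choice of $w$.* By Lemma 2.1.1(1,2), some $g\in\Gamma_{F_\infty}$ has no eigenvalue $1$ on $V'$, on the members of $\mathcal W$, or on their conjugates. Let $\mathcal N\subseteq\Gamma_{F_\infty}$ be the kernel of all these representations. Multiplying $g$ by the commutator of $g_1,g_2\in\mathcal N$ changes $h_{ij}(g)$ by
$$\pm\big(\langle s_i(g_1),s'_j(g_2)\rangle-\langle s_i(g_2),s'_j(g_1)\rangle\big).$$
Consider the resulting changes in $h(g)\pm h(g^c)$, for either sign.

If $k\neq-1$, then $W$, $W^\vee(1)$ and their conjugates are pairwise non-isomorphic. By Lemma 2.1.1(3), the changes span all matrices. If $k=-1$, take $s'_j=s_j^c$. The changes then span all symmetric or all alternating matrices, and these have even size. In every case the span contains an invertible matrix.

A subgroup of a vector space is Zariski dense in its span. So we may choose $g$ such that $h(g)\pm h(g^c)$ is invertible for both signs and all $W$.

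Choose $w$ with Frobenius element sufficiently close to $g$. Then (2) holds. All $S$-units are $\ell^m$-th powers modulo $w$, so class field theory gives $\varphi_w$ as in (1).

*The Selmer module.* Put $D=\mathrm{Hom}_O(O[\Delta],W/T)$. Let $\mathrm{Sel}\subseteq H^1(F,D)$ be defined by the images of the rational $H^1_f$ at $S$, no condition at $w$ and $w^c$, and the unramified condition elsewhere. Let $t=\delta-1$, where $\delta$ is the standard generator of $\Delta$. We claim that $t\cdot\mathrm{Sel}[t^2]$ has bounded order.

The module $D$ is injective over $O[\Delta]$, and $H^0(F,D)=H^0(F,W/T)$ is a fixed finite group. Hence $\mathrm{Sel}[t,\lambda]$ has bounded order, and it suffices to bound the exponent.

For the same reason, a bounded multiple of any $x\in\mathrm{Sel}[t^2]$ comes from $H^1(F,D[t^2])$. It is represented by a cocycle $s$ with values in $T/\ell^m$, which represents $tx$, and a cochain $u$ with values in $W/T$ such that $du=\varphi\cup s$. Here we view $\varphi$ as valued in $\ell^{-m}\mathbb Z/\mathbb Z$. The local cohomology groups of $W/T$ at $w$ and $w^c$ are bounded. So, after a further bounded multiplication, $s=\sum x_is_i$ with $x_i\in O$.

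For each $j$, the cochain $u\cup s'_j+\varphi\cup\sum_ix_i\eta_{ij}$ is a $2$-cocycle with values in $E/O(1)$. Its invariants vanish at $S$, where $\varphi=0$ and $u$ satisfies the Selmer condition. They also vanish at unramified places. At $w$, write $s=da$, so that $a=(\mathrm{Frob}_w-1)^{-1}s(\mathrm{Frob}_w)$ has bounded denominator. The cocycle becomes
$$(u+\varphi\cup a)\cup s'_j+\varphi\cup\Big(\sum_ix_i\eta_{ij}-a\cup s'_j\Big).$$
The first term has bounded order. The second has invariant $\ell^{-m}\sum_ix_ih_{ij}(g)$, up to a unit. The same holds at $w^c$ with $g^c$ in place of $g$, and with the same unit up to sign. The invariants sum to zero, so $\lambda^Cx_i\in\ell^mO$ for all $i$. This proves the claim.

*Conclusion.* Let $X$ be the Pontryagin dual of $\mathrm{Sel}$. By the claim, $tX/t^2X$ has bounded order. So the Fitting ideal of $tX$ contains an element $d_W$ with almost invertible augmentation. Then $td_W$ kills $X$. After applying the involution $\delta\mapsto\delta^{-1}$ if necessary, we find that $H^1_f(F,W\otimes\psi)=0$ whenever $\psi\neq1$ and $\psi(d_W)\neq0$.

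If $\theta\prod_Wd_W$ vanished at every $\psi\neq1$, it would be a multiple of the norm element, and its augmentation would be divisible by $\ell^m$. This is impossible for large $m$, so (3) holds. ∎

## 3. Preliminaries on automorphic representations

In §3.1 we state the results that we quote. In §3.2 we construct cusp forms with prescribed weights and nonzero central value.

### 3.1. Results from the literature

The *parameter* of a discrete automorphic representation of a unitary group is its base change $\boxplus_i\Pi^{(i)}[d_i]$. It is *generic* if all $d_i=1$. For a pair $\mathrm U_n\subset\mathrm U_{n+1}$, we may twist both parameters by the same conjugate self-dual character. This does not change $L(s,A\times B^\vee)$.

**(A1) Galois representations** [LTXZZ, §3.2], [Lab]. A regular $\Pi$ is tempered, and $\rho_\Pi$ is pure and satisfies local-global compatibility. A cohomological automorphic representation of a unitary group has a parameter, hence a Galois representation. For definite groups, base change is compatible with the local components at split places.

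If the weight and the level above $\ell$ are fixed, the lattices in these Galois representations are good for a single pair $(F',h)$. By the Chebotarev density theorem, the $O$-algebra generated by the Hecke operators at good split places, acting on finitely many such systems, carries the corresponding determinant.

**(A2) Endoscopic classification** [Mok, KMSW]. For a generic parameter, each member of the global packet has multiplicity $0$ or $1$. It is automorphic exactly when the product of its local characters is trivial on the element $s_i$ attached to each summand.

**(A3) The local Gan–Gross–Prasad conjecture** [BP, He]. For tempered parameters $A_v$ and $B_v$ of adjacent ranks, there is a unique pair $(\pi_v,\sigma_v)$ in the relevant Vogan packets with $\mathrm{Hom}(\pi_v,\sigma_v)\neq0$. For this pair, the integral of matrix coefficients is nonzero. The character of $\pi_v$ on a summand $A'$ is $\varepsilon(\frac12,A'\otimes B_v^\vee)$. If $v$ is archimedean and $A'$ has even rank, this sign is $-1$ to the number of pairs of weights $a<b$ of $A'$ and $B_v$.

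**(A4) The global Gan–Gross–Prasad conjecture** [BPCZ]. Let $A$ and $B$ be generic discrete parameters of adjacent ranks. Then $L(\frac12,A\times B^\vee)\neq0$ if and only if the period is nonzero on some cuspidal representation, with parameters $A^\vee$ and $B$, of some pair $\mathrm U(\mathrm V)\subset\mathrm U(\mathrm V\oplus F)$. If the weights interlace, then $\mathrm V$ is totally definite, by (A3) and the classical branching law.

**(A5) The tame norm relation** [LS, §4]; see also [CFL]. Let $f$ be an $O$-valued algebraic automorphic form on a definite pair, with parameters $A^\vee$ and $B$ and period $P(f)$. Let $w$ and $\Delta$ be as in Lemma 2.3.1(1). Then there is $\theta\in O[\Delta]$ such that

- the augmentation of $\theta$ is $L_w(\frac12,A\times B^\vee)^{-1}P(f)$, possibly with $w^c$ in place of $w$;
- $\psi(\theta)$ is the period of a vector in the twist by $\psi$ of the representation generated by $f$.

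The result in [LS] is an integral identity between functions on the local spherical variety. We apply the period map to it instead of the cycle class map.

### 3.2. Auxiliary cusp forms

Let $k\geq2$ be even, and let $A$ be regular of rank $k+1$. At each archimedean place, prescribe $k$ distinct weights. They are to be integral if $A$ is half-integral, and conversely. Assume that one of the following holds.

- (i) $A$ is cuspidal.
- (ii) $A=A_0\boxplus A_1\boxplus D$, with cuspidal summands of which only $D$ has odd rank, and:
  - $A_1$ is either absent, or has a discrete parameter at an inert place where $A_0$ is unramified;
  - either $A_0$ is square-integrable at a nonsplit finite place, or the total number of pairs $a<b$ is even, where $a$ is a weight of $A_0$ and $b$ is a prescribed weight at the same place.

Let $u$ be an inert place, $w$ and $w'$ split places, and $S_0$ a finite set of places. We take these to be disjoint, and such that $A$ and $F/F^+$ are unramified at all of them.

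**Proposition 3.2.1.** *There is a regular cuspidal representation $B$ of rank $k$ with the prescribed weights such that $L(\frac12,A\times B^\vee)\neq0$ and*

- *the parameter of $B_u$ is a given sum of distinct conjugate self-dual characters of the appropriate sign;*
- *$B_{w'}$ is an unramified twist of a given twist of the Steinberg representation;*
- *$B$ is unramified at $S_0$.*

*Proof.* At $u$ and at infinity, (A3) gives pairs $(\pi_v,\sigma_v)$. Here $\sigma_v$ is square-integrable, and $\sigma_u$ is supercuspidal. So $\sigma_v$ is a direct summand of the restriction of $\pi_v$. Choose a global pair $H\subset G$ of unitary groups that has these localizations and is unramified at $S_0$.

We complete these $\pi_v$ to a cuspidal representation $\pi$ of $G$ with parameter $A$, unramified at $S_0$. Since $k+1$ is odd, (A2) imposes a condition only for the summands of even rank. The place $u$ contributes $+1$ to each such condition. The condition for $A_0$ either holds by the parity assumption or can be met at the place where $A_0$ is square-integrable. The condition for $A_1$ can then be met at its inert place, where $s_0$ is trivial.

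Let $\sigma_w$ be supercuspidal, and let $\sigma_{w'}$ be the given twisted Steinberg representation. Both are weakly contained in the restrictions of the generic representations $\pi_w$ and $\pi_{w'}$. At $S_0$, take any spherical representation weakly contained in the restriction.

By the Burger–Sarnak principle [BS, HL], the product of all these $\sigma_v$ is weakly contained in the closure in $L^2([H])$ of the restrictions of the forms in $\pi$. The part of $L^2([H])$ that is supercuspidal at $w$ is cuspidal. So this product is a limit, in the Fell topology, of local components of cuspidal representations $\sigma^{(j)}$ with nonzero period against $\pi$.

For large $j$, the base change $B$ of $\sigma^{(j)}$ is cuspidal, has the required form at $u$ and $S_0$, and satisfies $L(\frac12,A\times B^\vee)\neq0$ by (A4).

By [MS], the local components of $B$ are induced from essentially square-integrable representations whose exponents have absolute value less than $\frac12-\frac1{k^2+1}$. At $w'$, the cuspidal support tends to a single segment. Any nontrivial partition of that segment has a piece of exponent at least $\frac12$. So $B_{w'}$ is a twisted Steinberg representation for large $j$.

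At an archimedean place, $B$ is induced from characters $z^{x_i}\bar z^{-x_{s(i)}}$, where $s$ is a permutation and $x_i+x_{s(i)}\in\mathbb Z$. The $x_i$ tend to the prescribed weights, whose differences are nonzero integers. The bound on exponents therefore forces $s=1$. Then $2x_i\in\mathbb Z$, so the $x_i$ equal the prescribed weights for large $j$. ∎

## 4. Level-raising at a non-tempered point

In this section we deduce the nonvanishing of a central value from the vanishing of two Selmer groups. We construct a non-tempered period in §4.1, raise its level in §4.2, and identify the congruent forms in §4.3. The CM field $K$ and the prime $\ell$ of this section will later be auxiliary ones.

**Theorem 4.0.1.** *Let $\Xi$ be a regular integral cuspidal representation of $\mathrm{GL}_a(\mathbb A_K)$, and let $\chi$ be a half-integral character. Let $\ell$ be an odd prime at which $K$, $\Xi$ and $\chi$ are unramified. Put $W=\rho_\chi\otimes\rho_\Xi^\vee$. Suppose that*

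- *(a) at each archimedean place, the weight of $\chi$ is at distance at least $\frac32$ from those of $\Xi$;*
- *(b) $\rho_\Xi$ is irreducible on $\Gamma_{K(\mu_{\ell^\infty})}$;*
- *(c) at some place $w_\chi$ where $\Xi$ is unramified, the reduction of $\rho_\chi$ has order greater than $2$ on inertia;*
- *(d) $a$ is odd, or $\Xi$ has a discrete parameter at an inert place;*
- *(e) $H^1_f(K,W)=H^1_f(K,W(-1))=0$.*

*Then $L(\frac12,\chi\times\Xi^\vee)\neq0$.*

### 4.1. A non-tempered period

**Lemma 4.1.1.** *There are definite unitary groups $H\subset G$ of ranks $a+1$ and $a+2$, and automorphic representations $\pi$ of $G$ and $\sigma$ of $H$, all unramified above $\ell$, such that*

- *$\pi$ has parameter $\Xi\boxplus\chi[2]$;*
- *$\sigma$ has parameter $\Xi'\boxplus\chi$, with $\Xi'$ cuspidal;*
- *the period on $\pi\otimes\sigma^\vee$ is nonzero.*

*Proof.* Consider unitary groups of rank $a$ whose signature at each archimedean place counts the weights of $\Xi$ above and below that of $\chi$. By (A2) and (d), one of them, say $G'$, has a cuspidal representation $\pi'$ that is holomorphic at infinity and unramified above $\ell$, and whose parameter is $\Xi\chi^{-1}$ times a splitting character.

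By (a), $\pi'_\infty$ is a discrete series representation that occurs in the Weil representation for the compact group $\mathrm U(a+2)$. At each finite place, $\pi'$ has a nonzero local theta lift to at least one hermitian space of rank $a+2$. At an inert place where $\pi'$ is unramified, it has a nonzero lift to both [AG]. So there is a definite space, unimodular above $\ell$, for which all local lifts are nonzero.

The Rallis inner product formula [Li, Ya] involves the value of the standard $L$-function at $\frac32$, which is nonzero. Hence the global lift $\pi$ is nonzero. Its parameter is $\Xi\boxplus\chi[2]$, up to the twist allowed in §3.1.

Fix a split place $w$. The representation $\pi_w=\Xi_w\times(\chi_w\circ\det)$ has a nonzero derivative of order $a+1$. By the Bernstein–Zelevinsky filtration, its restriction to $\mathrm{GL}_{a+1}$ meets a block whose cuspidal support contains a supercuspidal representation of $\mathrm{GL}_a$.

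Take a form in $\pi$ that lies in this block and is spherical above $\ell$. By weak approximation, a translate of it at the other places is nonzero on $[H]$. Let $\sigma$ be a constituent of this restriction. By the seesaw identity, $\sigma$ has a nonzero theta lift to $G'$. So its parameter has the form $\Xi'\boxplus\chi$, and the condition at $w$ makes $\Xi'$ cuspidal. ∎

Choose $O$-valued algebraic automorphic forms $f\in\pi$ and $f_1\in\sigma^\vee$ of neat level, with nonzero period $P$. Let $x$ be the system of Hecke eigenvalues of $f$. Then
$$\rho_x=\rho_\Xi\oplus\rho_\chi\oplus\rho_\chi(-1).$$

### 4.2. Raising the level

Apply §2.1 to $\rho_x\oplus\rho_{\Xi'}\oplus\epsilon$. This representation is crystalline, so inertia above $\ell$ maps into $\mathbf G^\circ$. That inertia group contains an element with $\epsilon=-1$. By Lemma 2.1.1(1,2), there is therefore $g\in\Gamma_K$ such that

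- $\epsilon(g)=-1$;
- the eigenvalues of $g$ on $\rho_\Xi\oplus\rho_\chi$ have distinct squares, and so do those on $\rho_{\Xi'}\oplus\rho_\chi$.

Let $v$ run through degree one places of $K$, split over $K^+$, whose Frobenius elements tend to $g$. Their norms $q$ tend to $-1$.

At $v$ the two groups are $\mathrm{GL}_{a+1}\subset\mathrm{GL}_{a+2}$. Write $X_i$ for the Bernstein elements of the Iwahori–Hecke algebras. Macdonald's formula computes the trace of $Q(X)f$ to spherical level, for a polynomial $Q$ and a spherical eigenvector $f$. It is $f$ times the symmetrization of $Q\prod_{i<j}\frac{qX_i-X_j}{X_i-X_j}$, evaluated at the Satake parameter. The same holds from a parahoric level, with the product taken over the roots outside the Levi subgroup.

First take $Q=\prod_iX_i^{i-1}\prod_{i<j}(X_i-qX_j)$ on $H$. We obtain a form $f_1^\flat\in\sigma^\vee$ of Iwahori level whose trace is $\pm\prod_{i\neq j}(q\beta_i-\beta_j)f_1$, where the $\beta_i$ are the Satake parameters of $f_1$. This factor is almost invertible.

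Let $\widetilde P$ be the period against $f_1^\flat$, for the Haar measure that gives the Iwahori subgroup volume $1$. Since $q(q-1)$ is a unit, $\widetilde P$ is $O$-valued on forms of arbitrary level at $v$. Moreover $\widetilde P(f)$ is almost invertible.

On $G$, let $P_\Xi$ be the polynomial whose roots are the Satake parameters of $\Xi_v$. Put $\mathcal Q=P_\Xi(X_1)P_\Xi(X_2)$. The form $\mathcal Qf$ has parahoric level of type $(2,a)$. In Macdonald's formula for its trace, only one term survives, namely the one in which $X_1$ and $X_2$ are the parameters of $\chi[2]$. This term is almost invertible. Hence
$$\widetilde P(g_v\mathcal Qf)\ \text{ is almost invertible, for a suitable } g_v\in\mathrm{GL}_{a+2}(\mathbb Z_q).\tag{4.1}$$

Let $T$ be the Hecke operator of the first simple reflection. Then $T+1$ is the trace to the next parahoric level. It is surjective because the level is neat, so we may write $f=(T+1)f''$. Put
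$$f'=\mathcal Q(T-q)f''.$$
Since $\mathcal Q$ commutes with $T$, we have
$$f'\equiv\mathcal Qf\pmod{q+1},\qquad (T+1)f'=0.\tag{4.2}$$

The form $f'$ has no component with eigenvalues $x$. Indeed, such a component would lie in a sum of copies of $\Xi_v\times(\chi_v\circ\det)$. The Jacquet module of this representation shows that $T$ acts by $q$ on the image of $\mathcal Q$. But $T$ acts on $f'$ by $-1$.

### 4.3. The congruent forms

Let $\mathbb T_v$ be the Hecke algebra of the forms on $G$ with Iwahori level at $v$, localized at the maximal ideal of $x$.

**Lemma 4.3.1.** *There are elements $t\in\mathbb T_v$, with $t(x)$ almost invertible, such that $\rho_\Xi$ is a summand of $\rho_y$ for every system $y$ with $t(y)\neq0$.*

*Proof.* Let $\mathcal E_v$ be the image of $\mathbb T_v[\Gamma_K]$ in $\prod_y\mathrm{End}(\rho_y)$. It is a good lattice. The image of $\Gamma_K$ in it is pro-$\ell$ over a fixed number field and is ramified at a bounded number of places. So it has a bounded number of topological generators. Each element of $\mathcal E_v$ is integral of degree $a+2$ over $\mathbb T_v$. By Shirshov's theorem, $\mathcal E_v$ has a bounded number of generators as a $\mathbb T_v$-module.

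By (c) and Hensel's lemma, an inertia element at $w_\chi$ gives an idempotent $e\in\mathcal E_v$ that lifts the projector onto $\rho_\Xi$. Put $\overline{\mathcal E}_v=\mathcal E_v\otimes_{\mathbb T_v,x}O$. We claim that $e\overline{\mathcal E}_v(1-e)$ has bounded order.

Suppose not, and choose an ultrafilter along which the order tends to infinity. Taking ultraproducts, form the finite-dimensional algebra
$$\mathcal A=E\otimes_O\varprojlim_k\ \prod\nolimits_{\mathcal U}\overline{\mathcal E}_v/\lambda^k .$$
It satisfies $e\mathcal A(1-e)\neq0$. By the Cayley–Hamilton identity, the kernel of $\mathcal A\to\mathrm{End}(\rho_x)$ is nil. So the simple $\mathcal A$-modules are the three constituents of $\rho_x$. It follows that there is a nonsplit extension between $\rho_\Xi$ and one of the other two.

Choose a lattice in this extension. Modulo $\lambda^k$, and for almost all $v$ in the sense of the ultrafilter, it is a good extension of Galois modules. Its class has coefficients in a fixed lattice in $W$, $W(-1)$ or a conjugate of one of these, reduced modulo $\lambda^k$.

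By the choice of $g$, the local cohomology groups at $v$ and $v^c$ are bounded. So $\lambda^C$ times this class lies in the cohomology of $\Gamma_{K,S}$, which is finite. The limits of these classes along the ultrafilter are compatible as $k$ varies. By Liu's theorem they define an element of the integral Selmer group, which is finite by (e). Thus our extension is killed by $\lambda^C$ modulo every $\lambda^k$. Hence it splits over $E$, a contradiction.

By the claim, the Fitting ideal of $e\mathcal E_v(1-e)$ contains an element $t_1$ with $t_1(x)$ almost invertible. If $t_1(y)\neq0$, then $e\rho_y$ is a summand of the semisimple representation $\rho_y$. This summand is conjugate self-dual. The coefficients of its characteristic polynomials are values of elements of $\mathbb T_v$.

Let $P(Z)$ be its Frobenius polynomial at $v$, and let $t_2$ be the resultant of $P(Z)$ and $P(qZ)$. Then $t_2(x)$ is almost invertible. If $t_1t_2(y)\neq0$, then $e\rho_y$ has no monodromy at $v$ or $v^c$, so it is unramified outside $S$.

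Lemma 2.2.2, applied to $\Xi$, now provides an element $t_3$, with $t_3(x)$ fixed and nonzero, such that $e\rho_y\simeq\rho_\Xi$ whenever $t_1t_2t_3(y)\neq0$. ∎

**Lemma 4.3.2.** *If $\rho_y=\rho_\Xi\oplus\rho''$, then $\Xi$ is a summand of the parameter of $y$.*

*Proof.* By (c), no Tate twist of $\rho_\Xi$ occurs in $\rho''$. So $\rho_\Xi$ is contained in the Galois representation of a cuspidal summand $y_1$ that occurs with $d=1$. The complement of $\rho_\Xi$ in $\rho_{y_1}$ cannot be a character, by the Jacquet–Shalika theorem.

Suppose that the complement is $\rho''$, and put $\omega=\det\rho''$. We use an exterior square argument in the manner of Ramakrishnan. We have
$$\wedge^2\rho_y\oplus\mathrm{Sym}^2\rho_\Xi\simeq(\rho_y\otimes\rho_\Xi)\oplus\omega,$$
and therefore
$$L^S(s,y_1,\wedge^2\otimes\omega^{-1})\,L^S(s,\Xi,\mathrm{Sym}^2\otimes\omega^{-1})=L^S(s,y_1\times\Xi\omega^{-1})\,\zeta_K^S(s).$$
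None of these functions vanishes at $s=1$, by Shahidi's theorem. So the left side has a pole there. This forces $y_1\simeq y_1^\vee\omega$ or $\Xi\simeq\Xi^\vee\omega$. In both cases $\rho_\Xi^\vee\omega$ occurs in $\rho_y$.

However, inertia at $w_\chi$ acts on the reduction of $\rho_\Xi^\vee\omega$ by $\bar\rho_\chi^2$. By (c), this character is neither $1$ nor $\bar\rho_\chi$. This is a contradiction, so $y_1=\Xi$. ∎

*Proof of Theorem 4.0.1.* A non-generic parameter as in Lemma 4.3.2 has the form $\Xi\boxplus\chi'[2]$. Here $\chi'$ is unramified at $v$, so it lies in a finite set independent of $v$. Multiplying $t$ by a fixed Hecke operator, we may assume that $t$ kills all these systems other than $x$.

Since $f'$ has no $x$-component, every constituent of $tf'$ has a generic parameter with $\Xi$ as a summand. By (4.1) and (4.2), $\widetilde P(g_vtf')\neq0$ when $q$ is sufficiently close to $-1$. So one of these constituents has a nonzero period against $\sigma$.

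By (A4), the corresponding central value is nonzero. It is a product of finite factors, one of which is $L(\frac12,\chi\times\Xi^\vee)$. ∎

## 5. Completion to an interlacing pair

In §5.1 we prove Theorem 1.1.8. In §5.2 we adapt the resulting pair to a given admissible $\iota$. Put $A_0=\Pi_0$ and $B_0=\Pi_1^\vee$. A place is called *new* if it is prime to $\ell$ and everything chosen so far is unramified there.

### 5.1. Proof of Theorem 1.1.8

*The summand $A_1$.* This summand is absent if $n_1=1$. Otherwise, at each archimedean place, choose a half-integer in every gap of $B_0$ that contains no weight of $A_0$. Add very large half-integers until there are $n_1-1$ in all.

Proposition 3.2.1(i) gives a cuspidal $A_1$ with these weights and with $L(\frac12,A_1\times B_0^\vee)\neq0$. We take $u$, $w$ and $w'$ to be new. At $w'$, we twist the Steinberg representation by a character of order greater than $2$ on inertia.

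Put $N'=n_0+n_1-1$. This is the rank of $A_0\boxplus A_1$.

*The summand $B_1$.* By automorphic induction, choose a half-integral cuspidal $D$ of rank $3$ such that $A_0\boxplus A_1\boxplus D$ is regular. By [PT, Theorem D], $\rho_{B_0}$ is irreducible at a set of primes of positive density. Let $\ell'$ be a new odd prime in this set. Let $u$ be a new inert place of $F^+$ whose norm is $-1$ modulo $\ell'$.

At each archimedean place, choose $N'+2$ integers as follows.

- Put one in every gap of $A_0\boxplus A_1$ that contains no weight of $B_0$.
- If (b) of Definition 1.1.4 holds and (a) fails, put two instead of one, at distance at least $3$, in a single long empty odd gap.
- At least two integers remain. Put them far from each other and from all other weights, with at least one at each end.

The parity in Proposition 3.2.1(ii) is that of the number of chosen integers lying in the odd gaps of $A_0$. These integers all lie in empty odd gaps. Since $(\Pi_0,\Pi_1)$ is unobstructed, the proposition applies.

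We obtain a cuspidal $B_1$ of even rank $N'+2$ such that $L(\frac12,(A_0\boxplus A_1)\times B_1^\vee)\neq0$ and

- $B_1$ is unramified above $\ell'$;
- $B_1$ is twisted Steinberg at a new place, as above;
- the parameter of $B_{1,u}$ is the sum of the trivial character and distinct wildly ramified characters.

Put $B=B_0\boxplus B_1$. At each archimedean place, list the weights of $A_0\boxplus A_1$ and of $B$ in order. The list begins and ends with weights of $B$, and no two weights of $A_0\boxplus A_1$ are adjacent. So there are exactly $d=n_1+1$ pairs of adjacent weights of $B$. By construction, each pair differs by at least $3$. Between the members of each pair, choose a half-integer at distance at least $\frac32$ from both.

*The summand $A_2$.* Choose a totally real cyclic extension $K^+/F^+$ of degree $d$ that is unramified above $\ell'$, split at $u$, and totally ramified at a new place. Put $K=FK^+$.

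Let $\chi$ be a half-integral character of $K$ whose weights above each archimedean place of $F$ are the $d$ half-integers just chosen. We take $\chi$ unramified above $u$ and $\ell'$. We also fix a new place of $F$ that is split over $F^+$ and splits completely in $K$. We take $\chi$ ramified at exactly one place $w_\chi$ above it, with inertial order an odd prime different from $\ell'$.

We now work $\ell'$-adically. For $i=0,1$, let $\Xi_i$ be the base change of $B_i$ to $K$, and put $W_i=\rho_\chi\otimes\rho_{\Xi_i}^\vee$.

Each $\rho_{\Xi_i}$ is irreducible. It remains irreducible over the cyclotomic tower. Otherwise it would be isomorphic to its twist by a finite order character ramified above $\ell'$, which is impossible for a crystalline representation. So (a)–(d) of Theorem 4.0.1 hold.

To obtain (e), we first make both numbers $\dim H^1_f(K,W_i)$ even. The representation $\mathrm{Ind}_K^{K^+}W_i$ is symplectic [BC2]. Let $\psi$ be an anticyclotomic character of order $\ell'$ that is trivial above $\ell'$. By the formula of Mazur–Rubin [MR] and Nekovář's comparison of local constants away from $\ell'$ [Ne], twisting by $\psi$ changes the parity of the Selmer rank exactly when it changes the global root number.

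Let $u'$ be an inert place of $K^+$ whose norm is $-1$ modulo $\ell'$. By the Grunwald–Wang theorem, we can take $\psi$ ramified at $u'$, trivial at the other bad places, and otherwise ramified only at split places. Then only the local root number at $u'$ can change.

Over an unramified quadratic extension, the root number of a conjugate-symplectic character of conductor $f$ is $(-1)^f$ times a constant. The root number of a representation $M\oplus M^{c\vee}$ is $1$ [GGP]. Hence:

- if $u'\mid u$, both parities change;
- if $u'$ is new, only the parity for $\Xi_0$ changes, because $\Xi_0$ has odd rank and $\Xi_1$ has even rank.

So after at most two twists of $\chi$, both ranks are even.

The representations $W_i$ and $W_i(-1)$ are now balanced, by (a) and (c). Lemma 2.3.1, with $\theta=1$, gives a further twist of $\chi$ for which (e) holds for both $i$.

Let $A_2$ be the automorphic induction of $\chi$ to $F$. By Theorem 4.0.1, $L(\frac12,A_2\times B^\vee)\neq0$. Thus $A=A_0\boxplus A_1\boxplus A_2$ and $B$ satisfy Theorem 1.1.8. ∎

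### 5.2. Adjustment at an admissible prime

We return to an admissible $\iota$.

The normal closure of inertia at the Steinberg place acts irreducibly on $\rho_{A_1}$, because it acts semisimply and contains a regular unipotent element. The same holds for $\rho_{B_1}$. The conjugates of $\chi$ over $F$ are ramified at different places. Together with (L1), this shows that

- the Galois representation of every summand of $A$ or $B$ is irreducible over $F(\mu_{\ell^\infty})$;
- $\rho_{A_i}\otimes\rho_{A_j}^\vee$ for $i\neq j$, and $\rho_{B_1}\otimes\rho_{B_0}^\vee$, are irreducible.

The ramification that we imposed shows that none of these tensor products is self-dual. They are therefore balanced of weight $0$.

**Lemma 5.2.1.** *After twisting $A_1$, $A_2$ and $B_1$ by anticyclotomic characters of finite order, we may assume that $L(\frac12,A\times B^\vee)\neq0$ and that $A$ and $B$ both satisfy the hypotheses of Lemma 2.2.2.*

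*Proof.* By (A4), there is a nonzero period on a definite pair. Apply Lemma 2.3.1 with $V'=\rho_A\otimes\rho_B^\vee$, with $\mathcal W=\{\rho_{A_1}\otimes\rho_{A_0}^\vee\}$, and with $\theta$ from (A5). We obtain $\psi$ such that the twisted Selmer group vanishes and $L(\frac12,A\psi\times B^\vee)\neq0$. In particular $L(\frac12,A_1\psi\times B^\vee)\neq0$, so we may replace $A_1$ by $A_1\psi$.

Next treat $A_2$ against $A_0$ and $A_1$ in the same way, and finally $B_1$ against $B_0$. The remaining Selmer groups are conjugate to these. ∎

**Lemma 5.2.2.** *In (L2) we may choose $\gamma$ so that, in addition, $\gamma^2$ has $1$ as a simple eigenvalue, and does not have the eigenvalue $-\xi$, on both $\rho_A$ and $\rho_B$.*

*Proof.* We treat the summands $A_1$, $B_1$, $A_2$ in this order. Each time we multiply $\gamma$ by an element $n$ that acts trivially on $F_{\mathrm{rflx}}(\mu_{\ell^\infty})$ and on the earlier representations. We need $(n\gamma)^2$ to avoid two given eigenvalues on the new summand.

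For $A_1$ or $B_1$, let $\mathbf N$ be the identity component of the Zariski closure of the image of the allowed elements $n$. It is reductive and contains a regular unipotent element. Our condition is Zariski open, so it suffices to meet it at one point of the coset $\mathbf N\gamma$.

Some point $\gamma'$ of this coset preserves a pinning of $\mathbf N$, and hence centralizes a principal $\mathrm{SL}_2$. This $\mathrm{SL}_2$ acts irreducibly, so $\gamma'^2$ is a scalar. For $t$ in its diagonal torus, the eigenvalues of $(t\gamma')^2$ are this scalar times $t^{2j}$. The exponents $j$ are odd, because the rank is even. So a general $t$ works.

For $A_2$, let $s\in\mathrm{Gal}(K/F)$ be the element of order $2$. Using inertia at the totally ramified place, we arrange that $\gamma$ acts on $K$ as $cs$. Multiplying $\gamma$ by an allowed $n\in\Gamma_K$ then multiplies the eigenvalues of $\gamma^2$ by the values at $n$ of the conjugates of $\rho_\chi/\rho_\chi^s$.

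These characters have infinite order on the group of allowed $n$. Indeed, a character trivial on that group is invariant under $s$, whereas these characters have infinite order and are inverted by $s$. A group is not a finite union of cosets of subgroups of infinite index, so some $n$ works. ∎

## 6. Cohomology of unitary Shimura varieties

From now on $F^+\neq\mathbb Q$. In §6.1 we find a Hecke operator that kills the cohomology outside the middle degree. In §6.2 we show that the middle cohomology is a Cayley–Hamilton module.

Let $X$ be a Shimura variety of neat level for a hermitian space of rank $n\geq2$ that has signature $(n-1,1)$ at one place and is definite at the others. It is projective over $F$. Let $\mathcal L$ be the local system given by a lattice in an algebraic representation, or by a finite quotient of such a lattice.

### 6.1. Vanishing outside the middle degree

Let $w$ be a degree one place of $F$, split over $F^+$. Suppose that it lies above a prime $q\neq\ell$ that is unramified in $F$ and at which the level is hyperspecial. Put
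$$P_w(Z)=\sum_j(-1)^jq^{j(j-1)/2}T_{w,j}Z^{n-j},\qquad \mathrm{Res}_w=\mathrm{Resultant}\big(P_w(Z),P_w(qZ)\big).$$
The operator $\mathrm{Res}_w$ is nonzero on a system of eigenvalues exactly when its parameter is generic.

Part (1) of the next proposition is a quantitative form of vanishing theorems of Boyer, Caraiani–Scholze and Koshikawa [Ko]. For a similar statement for quasi-split groups, see [AHTW].

**Proposition 6.1.1.**

1. *Suppose that $q$ splits completely in $F$. Then there are positive integers $d$ and $e$, depending only on $n$ and $q$, such that $\tau=d\,\mathrm{Res}_w^e$ kills $H^i(X_{\overline F},\mathcal L)$ for $i\neq n-1$. If $\mathcal L$ is a lattice, $\tau$ also kills the torsion in degree $n-1$.*
2. *The geometric Frobenius at $w$ satisfies $P_w$ on the part of the rational cohomology where $\mathrm{Res}_w$ is invertible.*

*Proof.* We use the smooth projective model at $w$ and its covers with Drinfeld level structure [RSZ, §4]. The model carries a one-dimensional $q$-divisible group $\mathcal G$ of height $n$. Up to fixed integer factors, the $T_{w,j}$ are given by finite flat correspondences. These preserve the stratum $X^h$ of the special fibre on which the connected part of $\mathcal G$ has height $h$.

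Let $\Phi$ be the self-map of $X^h$ that divides $\mathcal G$ by its connected subgroup of order $q$. Let $T'_b$ be the correspondence that divides $\mathcal G$ by the étale subgroups of $\mathcal G[q]$ of order $q^b$. It is defined on the perfection of $X^h$, and it commutes with $\Phi$.

The points of the Drinfeld cover above a point of $X^h$ are the surjections $\mathbb F_q^n\to\mathcal G^{\text{ét}}[q]$, all with the same multiplicity. Count the $j$-dimensional subspaces of $\mathbb F_q^n$ according to their intersection with the kernel and their image. This gives, on $H^*_c(X^h,\mathcal L)$,
$$T_{w,j}=\sum_{a+b=j}\begin{bmatrix}h\\a\end{bmatrix}_qq^{(h-a)b}\,\Phi^aT'_b .$$
By the $q$-binomial theorem,
$$P_w(Z)=\prod_{i=0}^{h-1}(Z-q^i\Phi)\cdot\sum_b(-1)^bq^{b(b-1)/2+hb}\,T'_bZ^{n-h-b}.$$
So if $h\geq2$, then $P_w(\Phi)=P_w(q\Phi)=0$, and a fixed integer multiple of $\mathrm{Res}_w$ kills $H^*_c(X^h,\mathcal L)$.

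In (1), $X^1$ is the ordinary locus. It is affine, because it is the nonvanishing locus of the Hasse invariant. Hence $H^i_c(X^1,\mathcal L)=0$ for $i<n-1$, which proves (1) in these degrees. The adjoint of $\mathrm{Res}_w$ is $\mathrm{Res}_w$ times a unit, so Poincaré duality with finite coefficients gives the degrees $i>n-1$. The torsion in degree $n-1$ is a quotient of $H^{n-2}(X_{\overline F},\mathcal L/\lambda^k)$ for large $k$.

For (2), the cohomology in question comes from $X^1$, where $P_w(\Phi)=0$. It remains to see that $\Phi$ is the Frobenius morphism of $X^1$. Every point of $X^1$ has a canonical lift, which is a special point. At a special point, the assertion is the reciprocity law of the canonical model. ∎

With the conventions of [LTXZZ, §3.2], part (2) says that Frobenius on the $y$-eigenspace of $H^{n-1}(X_{\overline F},\mathcal L(\lfloor\frac n2\rfloor))\otimes E$ satisfies its characteristic polynomial on $\rho_y^c$. The opposite convention would replace $\rho_y^c$ by $\rho_y$ everywhere below. This would not affect the conclusion, since $H^1_f(F,V)\simeq H^1_f(F,V^c)$.

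### 6.2. The Cayley–Hamilton identity

Arguments that pass from the congruence relation to the structure of the cohomology go back to Boston–Lenstra–Ribet; see also Emerton–Gee [EG] and Fayad–Nekovář [FN].

**Proposition 6.2.1.** *Let $y$ be a system of Hecke eigenvalues with generic parameter. Then every element of $E[\Gamma_F]$, acting on the $y$-eigenspace of $H^{n-1}(X_{\overline F},\mathcal L(\lfloor\frac n2\rfloor))\otimes E$, satisfies its characteristic polynomial on $\rho_y^c$.*

*Proof.* Call the weight *very regular* if, at each archimedean place, the weights are far apart and disjoint nonempty sets of weights have different averages. We treat this case first. All parameters are then generic.

Let $H$ be the semisimplification of the multiplicity space of a representation $\pi^\infty$ with eigenvalues $y$. By Matsushima's formula and (A2), each of the $n$ discrete series contributes at most a line to $H$. These lines lie in different steps of the Hodge filtration. So $H$ has distinct Hodge–Tate numbers at the distinguished embedding of $F$.

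Let $\mathbf G$ be the Zariski closure of the image of $\Gamma_F$ on $H\oplus\rho_y^c$, and let $\mathbf T$ be a maximal torus. By Proposition 6.1.1(2), every eigenvalue on $H$ of an element of $\mathbf G$ is also an eigenvalue on $\rho_y^c$. So the characters of $\mathbf T$ on $H$ form a subset of the distinct characters $\chi_1,\dots,\chi_n$ on $\rho_y^c$.

There is no relation $\chi_j^2=\chi_i\chi_k$ among distinct characters. Hence all the constituents for $\mathbf G^\circ$ are minuscule, and this subset spans a subrepresentation $\rho'\subseteq\rho_y^c$.

Let $g\in\mathbf G$ normalize $\mathbf T$. Let $I$ be a cycle, of length $k$, of the permutation by $g$ of the characters on $H$. On the corresponding lines, $g^k$ acts by a scalar $a_I$ in $H$ and by a scalar $b_I$ in $\rho'$. Replacing $g$ by $gt$, with $t\in\mathbf T$, multiplies both scalars by $\prod_{i\in I}\chi_i(t)$.

Different cycles have different average weights. So for general $t$, an eigenvalue of $gt$ on the cycle $I$ in $H$ can only match an eigenvalue on the same cycle in $\rho_y^c$. Thus $a_I=b_I$. Every semisimple element normalizes a maximal torus, so $H$ and $\rho'$ have the same character. Therefore $H\simeq\rho'$, which implies the proposition in this case.

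In general, fix $k$ and a very regular $\mathcal L'$. Let $X'\to X$ be a Galois cover at $\ell$ on which $\mathcal L/\lambda^k$ and $\mathcal L'/\lambda^k$ are trivial. Let $x\in O[\Gamma_F]$. By (A1), the coefficients of its characteristic polynomial are represented by Hecke operators, simultaneously for $(X,\mathcal L)$ and $(X',\mathcal L')$. Let $z$ be the operator obtained by substituting $x$ in this polynomial.

By the first case, $z$ kills $H^{n-1}(X'_{\overline F},\mathcal L')\otimes E$; we omit the Tate twists. By Proposition 6.1.1(1), $\tau^2z$ kills $H^{n-1}(X'_{\overline F},O/\lambda^k)$. By the Hochschild–Serre spectral sequence, $\tau^{n+1}z$ kills $H^{n-1}(X_{\overline F},\mathcal L/\lambda^k)$. The action of $z$ on the $y$-eigenspace does not depend on $k$, so it is zero. ∎

## 7. An explicit reciprocity law

In §7.1 we recall the semistable models of [LTXZZ]. In §7.2 we show that a certain class on them is highly ramified.

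### 7.1. Setup

Let $A$, $B$ and $\gamma$ be as in §5.2, and write $N=2r\geq4$. By (A4), we have the following data:

- totally definite hermitian spaces $\mathrm V^\circ\subset\mathrm V^\circ\oplus F$, with compatible neat levels that are hyperspecial outside $S$;
- coefficient lattices $L_0$ and $L_1$ of the weights of $A$ and $B$, with an equivariant map $L_1\to L_0$;
- the modules $\mathcal M_0$ and $\mathcal M_1$ of algebraic automorphic forms with these coefficients;
- a form $f_1\in\mathcal M_1$ with parameter $B$, and an $L_0^\vee$-valued form $f_0$ with parameter $A^\vee$, whose period $P$ is nonzero.

Let $\mathbb T_0$ and $\mathbb T_1$ be the abstract Hecke algebras at the good split places. Let $\phi_A\colon\mathbb T_0\to O$ be the character of $A$. Fix $\tau_\alpha\in\mathbb T_\alpha$ as in Proposition 6.1.1(1).

Let $\mathfrak p$ run through degree one primes of $F^+$, of norm $p$, whose arithmetic Frobenius elements tend to $\gamma$. They are inert in $F$, and [LTXZZ, §5] applies with $\mathbb Q_p^\Phi=\mathbb Q_{p^2}$. Divide the moduli schemes there by the auxiliary finite group $\mathfrak T$. We obtain a morphism
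$$i\colon\mathcal X_0\to\mathcal X_1$$
of projective, strictly semistable schemes over $\mathbb Z_{p^2}$, of relative dimensions $2r-1$ and $2r$. Their generic fibres come from Shimura varieties $X_0$ and $X_1$ over $F$ as in §6.

The geometric special fibre of $\mathcal X_\alpha$ is $\mathrm M^\circ_\alpha\cup\mathrm M^\bullet_\alpha$. Here $\mathrm M_\alpha^\circ$ is a disjoint union of projective spaces indexed by the definite Shimura set. The intersection $\mathrm M^\dagger_\alpha=\mathrm M^\circ_\alpha\cap\mathrm M^\bullet_\alpha$ is a Fermat hypersurface in each of them.

We use the maps $\mathrm{inc}$ of [LTXZZ, Construction 5.8.3] and the Hecke operators $\mathtt T^{\bullet\circ}$, $\mathtt T^{\circ\bullet}$, $\mathtt I$, $\mathtt R$, $\mathtt T$ at $\mathfrak p$ of [LTXZZ, Appendix B]. These make sense with coefficients in the local systems $\mathcal L_\alpha$. The identities among them remain true. Indeed, they can be checked modulo $\lambda^k$, after pulling back to a level where the local systems are trivial.

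Let $\{\alpha_i^{\pm1}\}$ and $\{1,\beta_i^{\pm1}\}$ be the Satake parameters of $A$ and $B$ at $\mathfrak p$. By [LTXZZ, Propositions B.3.5 and B.4.3], we have the following eigenvalues, up to signs and powers of $p$:
$$\mathtt I\text{ on }f_0:\ \prod_i(\alpha_i+\alpha_i^{-1}+2),\qquad\quad \mathtt T\text{ on }f_1:\ \prod_i(\beta_i+\beta_i^{-1}-2),$$
$$(p+1)\mathtt R-\mathtt I\text{ on }f_0:\ \prod_i(\alpha_i+\alpha_i^{-1}-p-p^{-1}).$$
By the choice of $\gamma$, the first two eigenvalues and $p^2-1$ are almost invertible. The third is nonzero because $A$ is tempered. Let $M$ be its valuation. Then $M\to\infty$.

### 7.2. The reciprocity law

Write $\mathcal X_\alpha^{\mathrm{ur}}$ and $X_\alpha^{\mathrm{ur}}$ for the base changes to $\mathbb Z_p^{\mathrm{ur}}$ and $\mathbb Q_p^{\mathrm{ur}}$.

**Lemma 7.2.1.** *There is a Frobenius-invariant class $z\in H^{2r}(\mathcal X_1^{\mathrm{ur}},\mathcal L_1(r))$ with the Hecke eigenvalues of $B$. Its restriction to $\mathrm M_1^\circ$ is zero, and its restriction to $\mathrm M_1^\bullet$ is an almost invertible multiple of*
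$$z^\bullet=\mathrm{inc}^\dagger_!(\mathtt If_1)+(p+1)^2\,\mathrm{inc}^\bullet_!(\mathtt T^{\bullet\circ}f_1).$$

*Proof.* By [LTXZZ, Proposition 5.8.6] we have $\mathrm{inc}_\dagger^*z^\bullet=0$. By the weak Lefschetz theorem, this means that $z^\bullet$ vanishes on $\mathrm M_1^\dagger$. By proper base change and the Mayer–Vietoris sequence, $(0,z^\bullet)$ lifts to $\mathcal X_1^{\mathrm{ur}}$. The lift is unique up to the image of the free module $H^{2r-1}(\mathrm M_1^\dagger,\mathcal L_1(r))$.

Every Hecke system in that module has $-p$ in its Satake parameter at $\mathfrak p$. This is [LTXZZ, Proposition 5.6.4], whose proof is local at $\mathfrak p$ and so applies to any weight. By (A1), some element of $\mathbb T_1$ acts, on these systems and on $B$, by the value of the Satake polynomial at $-p$. This element kills the ambiguity, and its eigenvalue on $f_1$ is almost invertible. Applying it to any lift gives $z$. ∎

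**Theorem 7.2.2.** *If $t\in\mathbb T_0$ kills the image of $i^*z$ in $H^{2r}(X_0^{\mathrm{ur}},\mathcal L_0(r))$, then $\phi_A(t)$ is divisible by $\lambda^{M-C}$.*

*Proof.* Define a functional on $H^{2r}(\mathcal X_0^{\mathrm{ur}},\mathcal L_0(r))$ by
$$\nabla(x)=\langle\mathrm{inc}_\circ^*x,\ \mathtt If_0\rangle+(p+1)\langle\mathrm{inc}_\bullet^*x,\ \mathtt T^{\bullet\circ}f_0\rangle .$$
It satisfies $\nabla(tx)=\phi_A(t)\nabla(x)$.

The first geometric reciprocity law [LTXZZ, Theorem 5.11.5(3)] says that $\langle\mathrm{inc}_\bullet^*i^*z^\bullet,\mathtt T^{\bullet\circ}f_0\rangle$ is the period of $\mathtt If_0\otimes\mathtt Tf_1$. So $\nabla(i^*z)$ is almost invertible. It therefore suffices to show that $\nabla(x)\in\lambda^{M-C}O$ whenever $x$ vanishes on the generic fibre.

By purity and the vanishing of $H^{2r-3}(\mathrm M_0^\dagger)$, such an $x$ is the Gysin image of a pair
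$$(v^\circ,v^\bullet)\in H^{2r-2}(\mathrm M_0^\circ,\mathcal L_0(r-1))\oplus H^{2r-2}(\mathrm M_0^\bullet,\mathcal L_0(r-1)).$$
Every $v^\circ$ is in the image of $\mathrm{inc}_!^\circ$. Put
$$\beta=\mathrm{inc}^\dagger_!+\mathrm{inc}^\bullet_!\mathtt T^{\bullet\circ}\colon\ \mathcal M_0^{\oplus2}\to H^{2r-2}(\mathrm M_0^\bullet,\mathcal L_0(r-1)).$$
Suppose first that $v^\bullet=\beta(g_1,g_2)$. Then [LTXZZ, Lemmas 5.9.3(7) and B.3.6] give
$$\nabla(x)=\pm\big\langle\mathtt I\big((p+1)\mathtt R-\mathtt I\big)g_2,\ f_0\big\rangle\in\lambda^MO.$$
In general, $\nabla(x)$ depends on $v^\bullet$ only through its projection to the generalized $A$-eigenspace of the rational cohomology. We show that this projection lies in $\lambda^{-C}\beta(\mathcal M_0^{\oplus2})$.

Let $\mu$ be the rank of $\mathcal M_0[A]$. The $A$-eigenspace of $H^{2r-2}(X_{0,\overline F})$ is zero. So the weight spectral sequence embeds the eigenspace for $\mathrm M_0^\bullet$ into that for $\mathrm M_0^\dagger$.

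The rational cohomology of $\mathrm M_0^\dagger$ in this degree is the sum of $\mathcal M_0\otimes E$ and the space of forms of Tate–Thompson type at $\mathfrak p$ [LTXZZ, Proposition 5.6.4]. Since no $\alpha_i$ equals $-1$, the packet of $A_{\mathfrak p}$ consists of one unramified principal series. This representation contains the Tate–Thompson type once [LTXZZ, Proposition C.2.1]. So the eigenspace has dimension at most $2\mu$.

On the other hand, the proof of [LTXZZ, Proposition 6.3.1] constructs an integral Hecke-equivariant map $\beta^*$ in the direction opposite to $\beta$, using cup product with a line bundle. It computes $\beta^*\beta$ as a $2\times2$ matrix of Hecke operators at $\mathfrak p$. This computation uses none of the hypotheses of that proposition. Put $c_i=\alpha_i+\alpha_i^{-1}-p-p^{-1}$. On $\mathcal M_0[A]$, the determinant of this matrix is, up to a sign and a power of $p$,
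$$(p+1)^2\prod_i(\alpha_i+\alpha_i^{-1}+2)\cdot\Big(\prod_ic_i+(p+1)(p-p^{-1})\sum_j\prod_{i\neq j}c_i\Big).$$
Exactly one of the $c_i$ tends to $0$, so this determinant is almost invertible.

Hence $\beta$ maps $\mathcal M_0[A]^{\oplus2}\otimes E$ isomorphically onto the eigenspace. The projection of $v^\bullet$ is $\beta(\beta^*\beta)^{-1}\mathrm{pr}_A\beta^*v^\bullet$, where $\mathrm{pr}_A$ is the projector on the fixed module $\mathcal M_0\otimes E$. Its denominators are bounded, as required. ∎

## 8. Proof of main theorems

In §8.1 we construct a global extension from the class $z$. In §8.2 we push it forward to a class with coefficients in a lattice of $V^\vee(1)$. In §8.3 and §8.4 we prove Theorems 1.1.6 and 1.1.1. We keep the setup of §7.

### 8.1. The global extension

Let $\varphi$ be an arithmetic Frobenius element of $F_{\mathfrak p}$. Let $\sigma$ be an element of inertia that generates its maximal pro-$\ell$ quotient. Fix lattices $T_0\subset\rho_{A_0}^c$ and $T_1\subset\rho_{B_0}^c$.

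Let $\bar z$ be the image of $z$ in $H^{2r}(X_{1,\overline F},\mathcal L_1(r))$. The rational $B$-eigenspace of this group is a Cayley–Hamilton module by Proposition 6.2.1. It is unramified outside $S$ by purity. So it is semisimple by Lemma 2.2.2.

The class $\bar z$ is fixed by $\varphi$. The eigenvalue $1$ of $\varphi$ on $\rho_B^c$ is simple and occurs on $\rho_{B_0}^c$. Hence $\bar z$ generates at most one copy of $\rho_{B_0}^c$. This representation has finitely many lattices up to homothety, and $\tau_1$ kills torsion. So there are an equivariant map
$$j\colon T_1\to H^{2r}(X_{1,\overline F},\mathcal L_1(r))$$
and a vector $e\in T_1$, fixed by $\varphi$, such that $j(e)$ is an almost invertible multiple of $\bar z$.

Consider the equivariant map of complexes
$$\tau_0\,i^*\tau_1\colon R\Gamma(X_{1,\overline F},\mathcal L_1(r))\to R\Gamma(X_{0,\overline F},\mathcal L_0(r)).$$
It is zero on cohomology, by Proposition 6.1.1(1). Its cone therefore gives an extension of $H^{2r}(X_{1,\overline F},\mathcal L_1(r))$ by $H^{2r-1}(X_{0,\overline F},\mathcal L_0(r))$.

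Let $H_0$ be the image of the latter group in the sum of those rational eigenspaces that are generic and congruent to $A$. The kernel of the map onto $H_0$ is killed by an element of $\mathbb T_0$ on which $\phi_A$ is almost invertible. Pulling back by $j$ and pushing out to $H_0$, we obtain a class
$$\kappa\in H^1(F,\mathrm{Hom}(T_1,H_0)).$$
Put $k=\kappa(\sigma)(e)\in H_0$.

**Lemma 8.1.1.**

1. *The extension defined by $\kappa$ is good, and it is unramified outside $S\cup\{\mathfrak p\}$.*
2. *On $H_0$, inertia at $\mathfrak p$ acts unipotently, and $(\varphi-p^2)(\sigma-1)=0$. For each system $y$ in $H_0$, the operator $\sigma-1$ has rank one on $\rho_y$.*
3. *We have $\varphi k\equiv p^2k$ modulo $(\sigma-1)H_0$.*
4. *If $t\in\mathbb T_0$ and $tk\in(\sigma-1)H_0$, then $\lambda^{M-C}$ divides $\phi_A(t)$.*

*Proof.* For (1), the local systems and the map between them are cut out by algebraic correspondences on Kuga–Sato varieties. So, rationally, the extension comes from the Abel–Jacobi class of a homologically trivial cycle, and it is de Rham. By Proposition 6.2.1, its constituents are $\rho_{B_0}^c$ and constituents of the $\rho_y^c$. A de Rham representation with semistable constituents is semistable, so the extension is good by (A1).

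Outside $S\cup\{\mathfrak p\}$, the constituents are unramified, of weights $0$ and $-1$. Monodromy lowers weights by $2$, so it vanishes there.

For (2), [LTXZZ, Lemma C.2.4] and temperedness show that the parameter of $y$ at $\mathfrak p$ is the sum of the two-dimensional Steinberg parameter and unitary unramified characters. Thus $1$ and $p^2$ are simple eigenvalues of $\varphi$ on $\rho_y$, and all other eigenvalues have absolute value $p$. So $\sigma-1$ maps the $y$-eigenspace of $H_0\otimes E$ into its generalized $p^2$-eigenspace for $\varphi$. This is a true eigenspace, by the Cayley–Hamilton identity.

Part (3) expresses the Frobenius invariance of the restriction of $\kappa$ to the inertia group $I_{\mathfrak p}$.

For (4), recall that $I_{\mathfrak p}$ has $\ell$-cohomological dimension $1$. So the Hochschild–Serre spectral sequence embeds $H^1(I_{\mathfrak p},H^{2r-1}(X_{0,\overline F},\mathcal L_0(r)))$ into $H^{2r}(X_0^{\mathrm{ur}},\mathcal L_0(r))$. Under this embedding, the connecting map of the cone sends $\bar z$ to $\pm\tau_0i^*\tau_1z$. Now (4) follows from Theorem 7.2.2. ∎

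### 8.2. Removing the auxiliary summands

The next proposition takes the place of arithmetic level-raising.

**Proposition 8.2.1.** *For large $M$, there is an equivariant map $\pi\colon H_0\to T_0/\lambda^M$ such that $\pi(k)$ is not divisible by $\lambda^C$.*

*Proof.* Let $\mathbb T$ be the image of $\mathbb T_0$ in $\mathrm{End}(H_0)\times O$, the second component being $\phi_A$. It is a reduced local ring that carries a determinant. By Proposition 6.2.1, $H_0$ is a Cayley–Hamilton module for this determinant.

Let $P_\varphi\in\mathbb T[Z]$ be the characteristic polynomial of $\varphi$, and put $\delta=P'_\varphi(p^2)$. Then

- $P_\varphi(p^2)$ kills $H_0$;
- $\phi_A(P_\varphi(p^2))$ has valuation $M$;
- $\phi_A(\delta)$ is almost invertible.

Let $Q$ be the adjugate of $p^2-\varphi$. It is a polynomial in $\varphi$, and it acts as $\delta$ wherever $\varphi$ acts as $p^2$. In particular, $Q(\sigma-1)=\delta(\sigma-1)$ on $H_0$.

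The $2\times2$ minors of an adjugate matrix are multiples of the determinant. By Procesi's theorem [Pr], matrix identities hold in Cayley–Hamilton algebras of characteristic zero. So on $H_0$ we have
$$QxQ=\mathrm{tr}(Qx)\,Q\qquad(x\in\mathbb T[\Gamma_F]).$$
Multiply this identity on the right by $\sigma-1$. Separately, apply it to $(\sigma-1)x$. We obtain
$$\delta\,Qx(\sigma-1)=\delta\,\mathrm{tr}(Qx)(\sigma-1),\qquad \delta\,\mathrm{tr}((\sigma-1)x)\,Q=\delta(\sigma-1)xQ .$$

Let $J\subseteq H_0$ be the sum of the images of all the operators $x(\sigma-1)$ and $\mathrm{tr}((\sigma-1)x)$. The two identities show that $\delta QJ\subseteq(\sigma-1)H_0$. By Lemma 8.1.1(3), $Qk\equiv\delta k$ modulo $(\sigma-1)H_0$. Hence $tk\in J$ implies $\delta^2tk\in(\sigma-1)H_0$. By Lemma 8.1.1(4), we conclude that
$$tk\in J\ \Longrightarrow\ \lambda^{M-C}\mid\phi_A(t).\tag{8.1}$$

The quotient $\overline H=H_0/J$ is good and unramified at $\mathfrak p$. Since $\sigma-1$ has rank at most one on each $\rho_y$, the determinant also becomes unramified at $\mathfrak p$ modulo the traces $\mathrm{tr}((\sigma-1)x)$. So $\overline H$ is a module over the algebra $\mathcal E$ of §2.2 for $\rho_A^c$. This algebra does not depend on $\mathfrak p$.

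Let $\eta$ be given by Lemma 2.2.2. Then $\eta\overline H$ is a module over the fixed order
$$\Lambda=\mathrm{im}\big(O[\Gamma_F]\to\mathrm{End}(\rho_A^c)\big).$$
It is killed by $P_\varphi(p^2)$, hence by $\lambda^M$. By (8.1), the element $\eta k\in\eta\overline H$ has order at least $\lambda^{M-C}$.

Choose an $O$-linear map $\eta\overline H\to O/\lambda^M$ that preserves the order of $\eta k$. It induces an equivariant map $\eta\overline H\to\mathrm{Hom}_O(\Lambda,O)/\lambda^M$. Now $\mathrm{Hom}_O(\Lambda,O)$ is a fixed lattice in a sum of copies of the $\rho_{A_i}^c$. Projecting to one copy, we obtain an equivariant map from $H_0$ to a fixed lattice in some $\rho_{A_i}^c$, taken modulo $\lambda^M$, such that the image of $k$ is not divisible by $\lambda^C$.

This image is an eigenvector of $\varphi$ with eigenvalue $p^2$. For $i\neq0$, the operator $\varphi-p^2$ has almost invertible determinant on $\rho_{A_i}^c$, by Lemma 5.2.2. So $i=0$ for large $M$. ∎

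### 8.3. Proof of Theorem 1.1.6

Construct $A$ and $B$ as in §5. The module $\mathrm{Hom}(T_1,T_0)$ is a lattice in $V^c\simeq V^\vee(1)$. Write it as $T^\vee(1)$, where $T\subset V$ is a lattice.

Suppose that $H^1_f(F,V)\neq0$. Then there is a nonzero class $s\in H^1_f(F^+,U)$ for some irreducible summand $U$ of $\mathrm{Ind}_F^{F^+}V$. Choose $\gamma$ for $U$ by Lemma 5.2.2.

By Lemma 2.1.1(3), $s$ is nonzero on the subgroup that acts trivially on $\rho_A$, $\rho_B$ and $F_{\mathrm{rflx}}(\mu_{\ell^\infty})$. So its values on this subgroup span $U$. Multiplying $\gamma$ by an element of this subgroup, we may assume that $s(\gamma)\notin(\gamma-1)U$.

Now regard $s$ as a class in $H^1_f(F,T)$, after scaling. Then $s(\gamma^2)$ is nonzero in the line $V/(\gamma^2-1)V$. By purity, $H^1(F_v,V)=0$ for $v\nmid\ell$. So after scaling again, $s$ is trivial at the places of $S$ not above $\ell$.

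Fix a large integer $m$. Choose $\mathfrak p$ so far along the sequence that $\varphi$ and $\gamma^2$ agree on $T/\lambda^m$ and on $s$ modulo $\lambda^m$, and that $M$ is large enough for Lemma 2.2.1. Let
$$\kappa'\in H^1(F,T^\vee(1)/\lambda^m)$$
be the reduction of $\pi_*\kappa$. We examine the local Tate pairings of $s$ with $\kappa'$.

- At the places of $S$ not above $\ell$, the class $s$ is trivial.
- At the places above $\ell$, $\kappa'$ comes from $H^1_g=H^1_f$, by Lemmas 8.1.1(1) and 2.2.1. So the pairing vanishes.
- Outside $S\cup\{\mathfrak p\}$, both classes are unramified.
- At $\mathfrak p$, the pairing is $\langle s(\varphi),\kappa'(\sigma)\rangle$, up to a unit.

The vector $\kappa'(\sigma)\in T^\vee/\lambda^m$ is fixed by $\gamma^2$. By Proposition 8.2.1, it is not divisible by $\lambda^C$. Since $1$ is a simple eigenvalue of $\gamma^2$, this vector is, up to an element of bounded order, an almost invertible multiple of a generator of $(T^\vee)^{\gamma^2=1}$. That generator does not vanish on $s(\gamma^2)$. So the pairing at $\mathfrak p$ has order at least $\lambda^{m-C}$.

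The constant $C$ does not depend on $m$. For $m>C$, the local pairings therefore do not sum to zero, which contradicts global reciprocity. ∎

### 8.4. Proof of Theorem 1.1.1

By [NT] and quadratic base change, $\mathrm{Sym}^aY_F$ and $\mathrm{Sym}^bY'_F$ correspond to cuspidal representations $\Pi_0$ and $\Pi_1$ of minimal weight. The pair is unobstructed by Remark 1.1.7(1). It remains to show that every $\iota$ is admissible.

By the theorems of Serre and Faltings, $\Gamma_{F^+}$ has open image in
$$\{(g,g')\in\mathrm{GL}(V_\ell Y)\times\mathrm{GL}(V_\ell Y'):\det g=\det g'\}.$$
This gives (L1). It also shows that the image of the coset $c\,\Gamma_{F_{\mathrm{rflx}}}$ contains a neighbourhood of the image of $c$. On each Tate module, $c$ has eigenvalues $1$ and $-1$.

Choose multiplicatively independent elements $\xi$ and $x$ of $\mathbb Z_\ell^\times$, close to $-1$ and $1$ respectively. We can find $\gamma_+$ and $\gamma_-$ in this coset such that

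- both have eigenvalues $x$ and $\xi/x$ on $V_\ell Y'$;
- $\gamma_\pm$ has eigenvalues $\pm1$ and $\pm\xi$ on $V_\ell Y$.

The eigenvalues of $\gamma_\pm^2$ on $\rho_0$ are $\xi^{2j}$ for $\frac{1-a}2\leq j\leq\frac{1+a}2$. On $\rho_1$ they are $(x^2/\xi)^{2j}$ for $|j|\leq\frac b2$. So the conditions on eigenvalues in (L2) hold.

The constituents of $\mathrm{Ind}_F^{F^+}V$ are the natural extension of $V$ to $\Gamma_{F^+}$ and its twist by the quadratic character of $F/F^+$. Since $a$ is odd, $\gamma_+$ has a fixed vector on the first and $\gamma_-$ has one on the second. Thus (L2) holds, and Theorem 1.1.6 applies. ∎
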